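# The free factor graph: acylindricity and finite asymptotic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{Out}(F_n)$ acts acylindrically on the free factor graph, and that this graph has finite asymptotic dimension. We also prove a positive lower bound, depending only on $n$, for the translation lengths of fully irreducible outer automorphisms.

## 1. Introduction

The curve graph of a surface has three basic large-scale properties.

- It is hyperbolic [MM], with a constant independent of the surface [A, B2, CRS, HPW].
- The mapping class group acts on it acylindrically [B1].
- It has finite asymptotic dimension [BeF].

The original proofs of the last two use finiteness properties of tight geodesics, which compensate for the failure of local finiteness.

Let $F=F_n$ be free of rank $n\ge3$. The *free factor graph* $\mathcal F$ has the conjugacy classes of nontrivial proper free factors as vertices, with edges given by inclusion. The best previous results towards the three properties are as follows.

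- Bestvina and Feighn [BF] proved that $\mathcal F$ is hyperbolic, that the loxodromic elements of $\mathrm{Out}(F)$ are the fully irreducible ones, and that these satisfy the WPD condition. By Osin [O], $\mathrm{Out}(F)$ therefore acts acylindrically and non-elementarily on *some* hyperbolic space. This does not give acylindricity on $\mathcal F$.
- Bestvina, Horbez and Wade [BHW] proved that $\partial\mathcal F$ has topological dimension at most $2n-2$. They proposed this as a step towards finite asymptotic dimension of $\mathcal F$.
- Handel and Mosher proved a uniform lower bound for positive translation lengths on the free *splitting* complex. They obtain only partial analogues of their quantitative theorems for free factor complexes; see [HM2].

To my knowledge, each of the following three statements was open.

**Theorem A.** *The action of $\mathrm{Out}(F_n)$ on $\mathcal F$ is acylindrical. More precisely, there is $C=C(n)$ such that, if $r\ge1$ and $d(x,y)\ge Cr$, then*
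$$\#\{g\in\mathrm{Out}(F_n): d(x,gx)\le r,\ d(y,gy)\le r\}\le Cr .$$

**Theorem B.** *The graph $\mathcal F$ has finite asymptotic dimension. More precisely, there is $C=C(n)$ such that, for every $r\ge1$, it has a cover by sets of diameter at most $Cr$ with every $r$-ball meeting at most $C$ of them.*

**Theorem C.** *There is $\tau_0=\tau_0(n)>0$ such that every fully irreducible element has stable translation length at least $\tau_0$ on $\mathcal F$.*

The starting point is the "common descendant" principle of [HM1, HH, CRS]: nearby objects, simplified towards a common target, soon acquire a common piece. Our main tool, Theorem 4.2, is a finiteness version of this principle. It says that the primitive classes in an entire half-space of $\mathcal F$ fall into boundedly many types. Two classes of the same type have the same subwords, up to a specified depth, in *every* basis in the opposite half-space. This takes the place of tight geodesics.

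Sections 3 and 4 prove Theorem 4.2. Sections 5, 6 and 7 prove Theorems B, C and A, respectively. All constants may depend on $n$.

## 2. Preliminaries

"Uniform", "boundedly many" and $O(1)$ refer to bounds depending only on $n$. We write $d$ for distance in $\mathcal F$, $(\cdot|\cdot)_o$ for the Gromov product, and $\delta$ for a hyperbolicity constant.

### Trees

A *tree* is a metric simplicial tree $T$ with a free minimal isometric $F$-action. Its vertices are its branch points, so $T/F$ has at most $3n-3$ edges. We use the following notation:

- $v(T)$ is the volume of $T/F$;
- $\operatorname{sys}(T)$ is the length of the shortest loop in $T/F$;
- $|z|_T$ is translation length, and $|p-q|$ is distance in a tree.

A ball of radius less than $\operatorname{sys}(T)/2$ embeds in $T/F$. It therefore meets each orbit at most once and has at most $2n$ boundary points. A *Cayley tree* is the universal cover of a marked rose with unit edges.

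A nontrivial conjugacy class is *simple* if it lies in a proper free factor. We place it in $\mathcal F$ at the smallest such factor. We place a tree $T$ at the set of factors represented by proper connected subgraphs of $T/F$. This set has diameter at most $4$, and distances to it are maxima, as in [BF].

By [BF, Lemma 3.3], if a simple class $z$ crosses some edge of $T/F$ at most $k$ times, then $d(z,T)\le6k+13$. So a simple class far from $T$ crosses every edge many times. Moreover,
$$d(z,T)\le 6\frac{|z|_T}{v(T)}+13,\qquad d(S,T)\le 6\frac{\operatorname{sys}(S)}{v(T)}+17, \tag{2.1}$$
the second inequality holding whenever there is an equivariant $1$-Lipschitz map $S\to T$.

A *line* $\ell$ is a pair of distinct points of $\partial F$, and $\ell_T$ is its realization in $T$. An *axis* of a class $z$ is the axis of one of its representatives. We say that $z$ *contains* a segment of $T$ if one of its axes does.

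Let $f:S\to T$ be equivariant and $1$-Lipschitz. Bounded cancellation [BFH1, Lemma 3.1] says that $f(\ell_S)$ contains $\ell_T$ and lies in its $v(S)$-neighborhood.

**Lemma 2.1.** *For such a map $f$, the following hold.*

(a) *If $[p,q]\subset\ell_S$, then $\ell_T$ contains every point of $[fp,fq]$ farther than $v(S)$ from both ends.*

(b) *If $p\in\ell_S$, and $fp$ lies in $\ell_T\cap\ell'_T$ farther than $v(S)$ from the ends of this overlap, then $p\in\ell'_S$.*

*Proof.* Part (a) holds because $fp$ and $fq$ are within $v(S)$ of $\ell_T$. For (b), orient the lines to agree on the overlap. If $p\notin\ell'_S$, then $p$ lies on the line joining their two forward ends, or on the line joining their two backward ends. In $T$, those lines are farther than $v(S)$ from $fp$, contradicting bounded cancellation. ∎

### Folding paths

Call an equivariant map $h:T_0\to T_\omega$ *foldable* if it is isometric on each edge and, at each vertex, does not identify all directions. A turn is *illegal* if its two directions are identified. Legal paths map isometrically, and every legal segment extends to a legal line.

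Folding all illegal turns at unit speed gives a *folding path* $(T_t)_{0\le t\le\omega}$, with foldable maps $f_{st}:T_s\to T_t$ [BF, Proposition 2.2]. Put $h_s=f_{s\omega}$, $v(t)=v(T_t)$ and $\ell_t=\ell_{T_t}$. We use the following standard properties [BF, §§2, 4].

**(P1)** We have $f_{st}p=f_{st}q$ if and only if $h_sp=h_sq$ and $h_s([p,q])$ lies in the closed ball of radius $t-s$ about $h_sp$ [BF, Lemma 2.3].

**(P2)** For $s\le t$, we have $t-s\le v(s)-v(t)\le 6n(t-s)$.

**(P3)** Each illegal turn of an axis cancels the axis at unit speed on both sides. Illegal turns may merge or disappear, but are never created.

Thus $\ell_t$ is obtained from an axis $\ell_s$ by collapsing the closed cancelled intervals, each of which contains an illegal turn. The preimage of $W\subset\ell_t$ under this monotone collapse is its *ancestor* $W_s$. The ancestor of an illegal turn has length at least $2(t-s)$. A legal segment of $\ell_s$ loses at most $t-s<v(s)$ at each end.

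Given a Cayley tree $H$, an element $a$ of its basis and any tree $T$, there is a folding path from a remetrized copy of $H$ to $T$ along which $a$ is legal. To construct it, send the base vertex to the axis of $a$, send edges to geodesics, and pull back the metric.

The next lemma is a form of the unfolding principle of [BF].

**Lemma 2.2.** *Let $a\ne b\in T_t$ have the same image $c\in T_\omega$. Let $p,q\in T_s$ be preimages of $a,b$, where $s\le t$. Then*
$$\{x\in[p,q]: |h_sx-c|>t-s\}$$
*is a nonempty open subset of $[p,q]$, and is independent of the choice of $p,q$.*

*Proof.* It is nonempty by (P1). For other preimages $p',q'$, we have $[p,q]\subset[p,p']\cup[p',q']\cup[q',q]$. By (P1), the first and last segments map into the ball of radius $t-s$ about $c$. ∎

For a simple class or a tree $z$, let $t(z)$ be a time minimizing $d(z,T_t)$. Write $s\ll t$ if $s<t$ and $d(T_s,T_t)$ exceeds a sufficiently large uniform constant. Write $z\ll t$ for $t(z)\ll t$, and similarly $t\ll z$. A statement with $\ll$ in its hypotheses asserts that some uniform threshold suffices.

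**Theorem 2.3** (Bestvina–Feighn). *The graph $\mathcal F$ is hyperbolic, and folding paths project to uniform reparametrized quasigeodesics. There is a uniform integer $I$ such that, for every folding path and simple class $z$:*

(i) *if $t\ll z$, then $z$ contains no legal segment of length $3v(t)$ in $T_t$;*

(ii) *if $z\ll t$, then every segment of length $Iv(t)$ in an axis of $z$ in $T_t$ contains a legal segment of length $3v(t)$.*

Indeed, (i) holds before the "left projection" of the factor supporting $z$, and (ii) holds after its "right projection", by the definitions of these projections. They are uniformly close in $\mathcal F$ [BF, Proposition 6.10], and coarsely agree with nearest-point projection [DT, Lemma 4.2].

By increasing a threshold, we may insert boundedly many well-separated times on either side of a given time. We always choose them at prescribed coarse distances from that time, so they do not depend on $z$. By (2.1), $s\ll t$ makes $\operatorname{sys}(T_s)/v(t)$ larger than any prescribed uniform constant.

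## 3. Boundedly many languages

Fix a folding path. For $s<t<\omega$, an *$(s,t)$-cusp* is an oriented segment $[p,q]\subset T_s$ of length $2(t-s)$ with the following property: it can be extended by an equal positive amount at both ends, so that the two halves of the extension are legal and have the same image in $T_\omega$.

By (P3), if the ancestor in $\ell_s$ of an illegal turn of $\ell_t$ contains just one illegal turn, then this ancestor is an $(s,t)$-cusp.

**Lemma 3.1.** *There is a uniform $N_1$ with the following property. If $s<u<t<\omega$ and $\operatorname{sys}(T_s)>2v(u)$, then the pairs $(f_{su}p,f_{su}q)$, over all $(s,t)$-cusps $[p,q]$, lie in at most $N_1$ orbits under $F$.*

*Proof.* The two extending germs of a cusp map to an ordered illegal turn of $T_t$. There are at most $(6n)^2$ orbits of such turns, so it suffices to consider cusps giving one fixed turn. Lemma 2.2, applied to the endpoints of small extensions, shows that all these cusps have the same midpoint $c$.

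Let $[p,q]$ and $[p',q']$ be two of them. Suppose that $[c,p]$ and $[c,p']$ agree for length $t-u$. Then $[p,p']$ lies in the union of their remaining parts, each of length $u-s$. By (P1), $f_{su}p=f_{su}p'$.

Since $t-u<v(u)<\operatorname{sys}(T_s)/2$, there are at most $2n$ segments of length $t-u$ starting at $c$. So there are at most $2n$ possibilities for $f_{su}p$, and likewise for $f_{su}q$. ∎

**Lemma 3.2.** *Let $\ell$ be an axis of a simple class $z\ll s$. Let $t\ge s$, and let $W\subset\ell_t$ be an open segment.*

(a) *If $|W|>Iv(s)$, then $W$ contains the image of a legal segment of $T_s$ longer than $v(s)$.*

(b) *If $|W|\le v(s)$, then $|W_s|\le Iv(s)$.*

(c) *If $|W|\le v(s)$ and $v(s)\ge2v(t)$, then $W$ has at most $6nI$ illegal turns.*

*Proof.* If $|W_s|>Iv(s)$, then $W_s$ contains a legal segment of length $3v(s)$. More than $v(s)$ of that segment survives to $W$. This proves (a) and (b).

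In (c), the ancestors of the illegal turns are disjoint. By (P2), each has length at least $2(t-s)\ge v(s)/(6n)$. Now apply (b). ∎

The *language* $\mathcal L_L(z,T)$ is the set of open segments of $T$ of length at most $L$ contained in $z$.

**Proposition 3.3.** *There is a uniform $N$ such that, for any times $s\le t$, the language $\mathcal L_{v(s)}(z,T_t)$ takes at most $N$ values as $z$ ranges over the simple classes with $z\ll s$.*

*Proof.* Put $k=6nI$ and $L=v(s)$. Choose times, independent of $z$, with
$$z\ll r\ll t_0\ll u_1\ll t_1\ll\dots\ll u_k\ll t_k\ll s .$$
Arrange that consecutive times $a\ll b$ in this list satisfy $\operatorname{sys}(T_a)>100I\,v(b)$. We construct boundedly many orbits of *test segments*, and show that the language of $z$ is determined by which of them $z$ contains.

*The test segments.* For $1\le i\le k$, let $\mathcal W_i$ consist of the open segments $V\subset T_{t_i}$ such that:

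- $V$ lies in an axis of some $z\ll s$, has radius $6Iv(t_i)$, and is centered at an illegal turn;
- $V$ has the same number $j$ of illegal turns as its ancestor in that axis at time $t_{i-1}$.

Lemma 3.2(c), applied from time $r$, gives $j\le k$. The ancestor at time $t_{i-1}$ of each illegal turn of $V$ is a $(t_{i-1},t_i)$-cusp. Hence
$$V_{u_i}=\sigma_0\rho_1\sigma_1\cdots\rho_j\sigma_j ,$$
where, by Lemma 3.1, each $\rho_a$ lies in one of $N_1$ orbits of oriented segments. The $\sigma_a$ map isometrically onto the legal pieces of $V$, so they are shorter than $\operatorname{sys}(T_{u_i})/2$.

Consequently, once $\rho_a$ is given, there are at most $N_1$ choices for $\rho_{a+1}$. Once all the $\rho_a$ and the index of the central turn are given, the lengths of $\sigma_0$ and $\sigma_j$ are determined. Each of these two segments then has at most $2n$ choices. The endpoints of $V_{u_i}$ determine $V$. Thus $\mathcal W_i$ consists of boundedly many orbits.

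Let $\mathcal W_0$ consist of the images in $T_t$ of the legal open segments of radius $L$ centered at vertices of $T_{t_k}$. Since $L<\operatorname{sys}(T_{t_k})/2$, this family also consists of boundedly many orbits.

*The tests determine the language.* Let $\ell$ be an axis of $z\ll s$, and let $W\subset\ell_t$ be an open segment of length at most $L$. We show that one of two things happens: every simple $z'\ll s$ contains $W$, or $z$ contains a test segment whose presence in any axis forces that axis to contain $W$.

Let $W^+$ be obtained by extending $W$ along $\ell_t$ by $L$ at both ends.

**Case 1: the ancestor of $W^+$ at time $t_k$ contains an illegal turn $c_k$.** Successively choose an illegal turn $c_{i-1}\in\ell_{t_{i-1}}$ in the ancestor of $c_i$. For $0\le i\le k$, let $V_i\subset\ell_{t_i}$ be the open segment of radius $6Iv(t_i)$ centered at $c_i$.

By Lemma 3.2(b), the ancestor of $V_i$ at time $t_{i-1}$ lies in $V_{i-1}$. The numbers of illegal turns in $V_0,\dots,V_k$ are therefore nonincreasing, and by Lemma 3.2(c) they lie between $1$ and $k$. Two consecutive numbers agree, so $V_i\in\mathcal W_i$ for some $i\ge1$.

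Extend $W^+$ by a further $2v(t_i)$ at both ends. The result is shorter than $5v(t_i)$, so by Lemma 3.2(b) its ancestor at time $t_i$ has length at most $5Iv(t_i)$. This ancestor contains $c_i$, and hence its closure lies in $V_i$. By Lemma 2.1(a), every line containing $V_i$ in $T_{t_i}$ contains $W$ in $T_t$.

**Case 2: the ancestor of $W^+$ at time $t_k$ is legal.** If $W_{t_k}$ contains a vertex, then $W\subset V\subset W^+$ for some $V\in\mathcal W_0$.

Otherwise $W$ lies in the image of an edge of $T_{t_k}$. We claim that every simple $z'\ll s$ contains all such images. By Lemma 3.2(a), $z'$ contains in $T_t$ the image of a legal segment of $T_{t_0}$ longer than $v(t_0)$. That segment has a subsegment $[p,\gamma p]$ projecting to an embedded circle. The class $\gamma$ is primitive and far from $T_{t_k}$, so it crosses every edge of $T_{t_k}/F$ at least twice. The image of $[p,\gamma p]$ in $T_{t_k}$ contains a period of the axis of $\gamma$, and hence a translate of every edge. This proves the claim. ∎

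## 4. The finite type theorem

We now pass from the trees on one folding path to arbitrary bases beyond them. The device of folding only down to a prescribed scale is adapted from [BF, §6].

**Lemma 4.1.** *Let $H$ be a Cayley tree, and suppose $s\ll t\ll H$. Let $\sigma\subset T_t$ be the image of a legal segment of length $7v(s)$ in $T_s$. Then there is an edge of $H$ crossed by every line that contains $\sigma$ in $T_t$.*

*Proof.* Let $a$ be a basis element of $H$. Take an auxiliary folding path from a remetrized $H$ to $T_t$ along which $a$ is legal. Since $a$ is far from $T_t$, its initial volume is at least $|a|_{T_t}>10n\,v(t)$. Let $U$ be the tree on this path with volume $\mu=10n\,v(t)$.

By (2.1), $d(U,T_t)=O(1)$, so $a$ crosses every edge of $U/F$. The longest edge $e$ has length greater than $3v(t)$, and its lifts map isometrically into axes of $a$ in $T_t$. By Theorem 2.3(i), their images are *not legal for the original path*.

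Take an axis $\ell$ containing $\sigma$. Remove length $2\mu$ from both ends of $\sigma$, and let $\hat\sigma\subset\ell_U$ be the ancestor, along the auxiliary path, of the remaining open segment. By Lemma 2.1(b), every line containing $\sigma$ in $T_t$ contains $\hat\sigma$ in $U$.

Suppose that two distinct points of $\hat\sigma$ have the same image in $T_t$. Every line containing $\sigma$ passes through preimages of both points in the remetrized $H$. By Lemma 2.2 for the auxiliary path, all these lines share a nondegenerate segment of $H$. They therefore share an edge, as required.

Otherwise $\hat\sigma$ maps isometrically into $\sigma$, which is legal for the original path. So $\hat\sigma$ contains no lift of $e$. After removing length $\mu$ from both ends, it projects into the core of a component of $U/F-\operatorname{int}(e)$. Extend this reduced path to a cyclically reduced loop $b$ in that core. Then $b$ is simple and uniformly close to $U$, so $s\ll b$.

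By Lemma 2.1(a), $b$ contains all of $\sigma$ except at most $4\mu$ at each end. We may assume $v(s)>8\mu$. Apply Lemma 2.1(b) to $f_{st}$ and a legal line extending the given segment of $T_s$. It shows that $b$ contains a legal segment of length $4v(s)$ in $T_s$. This contradicts Theorem 2.3(i). ∎

**Definition.** An edge path $w$ in a Cayley tree $H$ is *$D$-deep* if $(z|z')_H\ge D$ for all primitive classes $z,z'$ containing $w$. It is *minimal* if no proper subpath is $D$-deep. The *$D$-germ* $\mathfrak g_D(z,H)$ of a primitive class $z$ is the set of minimal $D$-deep paths contained in $z$.

This definition is natural under $\mathrm{Out}(F)$. It gives immediately
$$\mathfrak g_D(z,H)=\mathfrak g_D(z',H)\ne\emptyset\quad\Longrightarrow\quad (z|z')_H\ge D. \tag{4.1}$$

**Theorem 4.2** (Finite type). *There are uniform $K,N$ with the following property. Let $o$ be a vertex on a geodesic $[x,y]$ in $\mathcal F$, and put*
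$$Z=\{z\text{ primitive}:(z|x)_o\ge K\},\qquad \mathcal H=\{H\text{ a Cayley tree}:(H|y)_o\ge K\}.$$

(a) *There is a partition of $Z$ into at most $N$ parts such that, for $z,z'$ in the same part,*
$$\mathfrak g_D(z,H)=\mathfrak g_D(z',H)\neq\emptyset\quad\text{for all }H\in\mathcal H\text{ and all }D\le d(o,H)-K.$$

(b) *There are a tree $T$ and a number $M$, depending on $x,y,o$, such that $|z|_T\le M|z|_H$ for all $z\in Z$ and $H\in\mathcal H$.*

*Proof.* We may assume that both sets are nonempty. Take a folding path from a tree near $x$ to a tree near $y$, and a time $s$ with $d(T_s,o)=O(1)$. If $K$ is large enough, hyperbolicity gives times with
$$z\ll q\ll r\ll s\ll t\ll H\qquad\text{for all }z\in Z,\ H\in\mathcal H.$$
Put $T=T_t$ and $B=2Iv(r)$. Arrange that $v(r)\ge7v(s)$ and $v(q)\ge5B$. Partition $Z$ according to $\mathcal L_{v(q)}(z,T)$. By Proposition 3.3, there are at most $N$ parts.

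Fix $H\in\mathcal H$ and an oriented axis $\ell$ of $z\in Z$. Cut $\ell_T$ into consecutive blocks of length $B$, indexed by $j\in\mathbb Z$. By Lemma 3.2(a), block $j$ contains a segment $\sigma_j$ as in Lemma 4.1. Let $e_j\subset\ell_H$ be an edge provided by that lemma.

Let $P_j\subset\partial F$ be the set of ends projecting to $\ell_T$ at or before the start of $\sigma_j$. Let $Q_j$ be the set of ends projecting at or after its end. A line contains $\sigma_j$ exactly when it joins $P_j$ to $Q_j$. Thus, if $X_j$ is the set of ends behind $e_j$ in $H$, we have
$$P_j\subset X_j\subset\partial F-Q_j\subset P_{j+1}. \tag{4.2}$$
So the $e_j$ occur in weakly increasing order along $\ell_H$. Also $e_j\ne e_{j+2}$, because a vertex inside $\sigma_{j+1}$ provides an end in $Q_j\cap P_{j+2}$.

Let the representative $z$ translate $\ell$ forwards. If $j\le m|z|_T/B-1$, then $z^m\sigma_0$ lies beyond block $j$. Hence $X_j\subset z^mP_0\subset z^mX_0$, and so $m|z|_H\ge\lfloor j/2\rfloor$. Letting $m\to\infty$ proves (b), with $M=2B$.

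For (a), let $w_j$ be the edge path from $e_j$ to $e_{j+2}$, inclusive. By (4.2), a line containing $w_j$ in $H$ joins $P_{j+1}$ to $Q_{j+1}$. It therefore contains $\sigma_{j+1}$ in $T$. By Lemma 2.1(b), it contains a legal segment of length $3v(s)$ in $T_s$.

By Theorem 2.3(i), every primitive class $z'$ containing $w_j$ thus projects to the folding path before $T_s$, or within $O(1)$ of it. Since $s\ll H$, a geodesic from $H$ to $z'$ passes within $O(1)$ of $o$. Hence $w_j$ is $D$-deep for every $D\le d(o,H)-K$, provided $K$ is large enough. In particular, $\mathfrak g_D(z,H)\ne\emptyset$.

Finally, let $w\subset\ell_H$ be a minimal $D$-deep path. Let $j$ be the last index for which $e_j$ strictly precedes $w$. Since $w$ cannot properly contain $w_{j+1}$, it lies in the path from $e_j$ to $e_{j+3}$. Every line containing blocks $j,\dots,j+3$ in $T$ therefore contains $w$ in $H$. So every class in the same part as $z$ contains $w$. By symmetry, the germs agree. ∎

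## 5. Proof of Theorem B

We subdivide annuli, as in [BeF], but use germs in place of tight geodesics. Primitive classes are $1$-dense among the vertices of $\mathcal F$, so it suffices to cover them.

Fix a Cayley tree $H$ and an element $y$ of its basis. Given $r\ge1$, let $R$ be a sufficiently large uniform multiple of $r$. Put $j(z)=\lfloor d(z,H)/R\rfloor$. Give all primitive classes with $j(z)\le1$ a single label. Give a class with $j(z)=j\ge2$ the label
$$\bigl(j,\ \mathfrak g_{(j-1)R}(z,H)\bigr).$$

Consider the ball of radius $r$ about a vertex $x$. At most two values of $j$ occur in it. For such a value $j\ge2$, let $o\in[x,y]$ be at distance $\lfloor(j-\frac12)R\rfloor$ from $y$. In the notation of Theorem 4.2, all primitive classes in the ball belong to $Z$. Moreover, $H\in\mathcal H$ and $(j-1)R\le d(o,H)-K$. So the corresponding germs are nonempty and take at most $N$ values. The ball therefore meets at most $2N$ label classes.

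By (4.1), two classes with the same label are at distance at most $4R+O(1)$. This proves Theorem B, with $\operatorname{asdim}\mathcal F\le2N-1$. ∎

## 6. Proof of Theorem C

We construct a uniformly Lipschitz "level" function that a given fully irreducible element shifts by one. It plays the role of the nesting lemma of [MM].

**Lemma 6.1.** *If $\psi$ is fully irreducible and $w$ is a nontrivial conjugacy class, then $w,\psi w,\dots,\psi^{2n}w$ together cross every edge of $T/F$, for every tree $T$.*

*Proof.* Otherwise they are carried by a proper free factor system $\mathcal B$. Using the meet of free factor systems [BFH2, §2.6], put
$$\mathcal B_i=\mathcal B\wedge\psi^{-1}\mathcal B\wedge\dots\wedge\psi^{-i}\mathcal B\qquad(0\le i\le2n).$$
These systems decrease, and all carry $w$. The complexity $\sum(2\operatorname{rank}-1)$, summed over components, is strictly monotone and lies between $1$ and $2n-2$. So for some $i$ we have $\mathcal B_i=\mathcal B_{i+1}\sqsubset\psi^{-1}\mathcal B_i$. Equality of complexities shows that $\mathcal B_i$ is $\psi$-invariant, a contradiction. ∎

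Let $\phi$ be fully irreducible. By [BH, §1], it has an expanding irreducible train track representative $f:G\to G$ with no vertices of valence one or two. Full irreducibility makes the transition matrix primitive, and this matrix has size at most $3n-3$. After replacing $\phi$ by a uniformly bounded power, we may therefore assume that the image of each edge crosses every edge at least $100n$ times.

Give $G$ the eigenmetric of volume one. The stretch factor satisfies $\lambda\ge100n$, every edge has length at least $1/\lambda$, and every vertex has a legal turn. In this section, "legal" means legal for all iterates of $f$.

Choose a lift $\tilde f$ and an automorphism $\Phi$ with $\tilde fg=\Phi(g)\tilde f$. For $j\in\mathbb Z$, let $T_j$ be $\tilde G$ with its metric multiplied by $v_j=\lambda^{-j}$, and with $g$ acting as $\Phi^j(g)$. Then $v(T_j)=v_j$, and all edges of $T_j$ have length at least $v_{j+1}$. The maps $\tilde f^{\,i}:T_j\to T_{j+i}$ are foldable and are isometric on legal paths. The number of illegal turns of a loop in $T_j/F$ is nonincreasing in $j$.

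**Lemma 6.2.** *Let $\alpha\subset T_j$ be a legal segment of length at least $3v_j$, and let $J\ge j$. If $w\in F$ moves every point of the image of $\alpha$ in $T_J$ by less than $v_{j+1}$, then $w=1$.*

*Proof.* Extend $\alpha$ to a legal line $\ell$, and let $p$ be the midpoint of $\alpha$. In $T_J$, the image of $wp$ lies in the overlap of $\ell$ and $w\ell$. Its distance from the ends of the overlap is at least $\frac32v_j-v_{j+1}>v_j$. By Lemma 2.1(b), $wp\in\ell_{T_j}$. This line maps isometrically, so $|p-wp|<v_{j+1}\le\operatorname{sys}(T_j)$. ∎

Define the *level* of a nontrivial class by
$$\operatorname{lev}(z)=\inf\{j: z\text{ contains a legal segment of length }3v_j\text{ in }T_j\}.$$
By Lemma 2.1(a), $z$ contains the image of the middle third of such a segment in all later trees. So the defining property persists as $j$ increases. If $\operatorname{lev}(z)<j\le0$, Lemma 6.2 gives $|z|_{T_0}\ge v_{j+1}$. Thus $\operatorname{lev}(z)>-\infty$. By construction,
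$$\operatorname{lev}(\phi z)=\operatorname{lev}(z)-1. \tag{6.1}$$

**Lemma 6.3.** *Put $J_1=2n+6$. Suppose that $z$ lies in a proper free factor $A$, and that $\operatorname{lev}(z)\le j-J_1$. Then there is a foldable map $U\to T_j$ such that:*

- *$v(U)=20n^2v_j$;*
- *the minimal $A$-subtree of $U$ maps isometrically;*
- *every edge of $U$ maps isometrically onto a legal segment;*
- *$z$ crosses every edge of $U/F$.*

*Proof.* We may take $j=0$. Put $V=20n^2$. Attach a rose for a complementary factor to the core graph of $A$ over $G$, and map its petals to reduced paths. This gives a foldable map $U_0\to T_0$ that is isometric on the minimal $A$-subtree. Fold until the volume is $V$, and call the result $U$. If $v(U_0)\le V$, take $U=U_0$ instead.

Fix an edge $e$ of $G$. Since $f(e)$ repeats an oriented edge, it contains a period of some legal loop $\gamma$ followed by one more edge of that loop.

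Let $3\le i\le2n+3$. Since $\operatorname{lev}(z)\le-i-3$, the class $z$ contains in $T_0$ the image of a full edge of $T_{-i-2}$. It therefore contains the image of a lift of $f(e)$ in $T_{-i}$. So an axis of $z$ in $T_0$ overlaps the legal axis of a representative $\gamma_i$ of $\phi^i\gamma$ in length at least
$$|\gamma_i|_{T_0}+\lambda^{i-1}>|\gamma_i|_{T_0}+4V.$$

Choose $p$ on the axis of $\gamma_i$ in $U$ so that $p$ and $\gamma_ip$ map into this overlap, farther than $V$ from its ends. By Lemma 2.1(b), $[p,\gamma_ip]$ lies in the axis of $z$ in $U$, and so maps isometrically. Hence every edge crossed by $\gamma_i$ in $U/F$ is crossed by $z$ and has legal image.

By Lemma 6.1, the $\gamma_i$ together cross every edge. In particular $U\ne U_0$, since in $U_0$ the class $z$ misses the attached petals. So $v(U)=V$. ∎

The next lemma is the main point of this section. Its bound does not depend on $\lambda$.

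**Lemma 6.4.** *For each $k$ there is $J_2(k)$, depending only on $k$ and $n$, such that a simple class $\gamma$ with at most $k$ illegal turns in $T_j/F$ satisfies $\operatorname{lev}(\gamma)\le j+J_2(k)$.*

*Proof.* Before time $\operatorname{lev}(\gamma)$, the number of illegal turns is positive and nonincreasing. After shifting indices and decreasing $k$, it suffices to rule out the following situation when $J$ is large in terms of $k$ and $n$:

> $\operatorname{lev}(\gamma)>2J$, and $\gamma$ has exactly $k\ge1$ illegal turns in each of $T_0/F,\dots,T_{2J}/F$.

**Step 1: subdivide the axis.** No maximal legal segment disappears during these iterations. So we can choose points $p_a$, $a\in\mathbb Z$, one inside each successive maximal legal segment of the axis in $T_0$, which survive all $2J$ iterations and satisfy $p_{a+k}=\gamma p_a$. For $0\le i\le2J$, the segment
$$\rho_a^i=[\tilde f^ip_a,\tilde f^ip_{a+1}]\subset T_0$$
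has length at most $6$. It consists of two legal sides meeting at an illegal turn.

Put $h=\tilde f^J:T_0\to T_J$. For $i\le J$, the $h$-images of the endpoints of $\rho_a^i$ are within $\epsilon=6\lambda^{-J}$ of each other. Let $\theta_a^i$ be the length cancelled by $h$ on each side of $\rho_a^i$. Each side then has length between $\theta_a^i$ and $\theta_a^i+\epsilon$.

**Step 2: choose two scales.** By van der Waerden's theorem, there is $M=M(k,n)$ such that every coloring of $\{0,\dots,M\}$ with $(N_1+1)^k$ colors contains a monochromatic arithmetic progression of length $2n+2$. Put $Q=M+k+4$, and take $J\ge Q\bigl(k(M+1)+3\bigr)$.

Let $(S_t)$ be the folding path of $h$, with volume $v(t)$. Consider the times at which the volume is $\lambda^{-qQ}$, for $1\le q\le k(M+1)+2$. There are at most $k(M+1)$ numbers $\theta_a^i$ with $i\le M$. So there are two consecutive such times $u<t$ for which none of these numbers lies in $(u,t]$.

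Put $\eta=2v(t)$. Our choices give $\epsilon\le v(t)$ and
$$\operatorname{sys}(S_0)>2v(u),\qquad (2k+2)\eta<\frac{v(u)}{3n},\qquad 4\lambda^M\eta<\lambda^{-2}. \tag{6.2}$$
By (P2), we also have $t\ge c:=1/(12n)$.

Call $\rho_a^i$ *short* if $\theta_a^i\le u$. By (P1), its endpoints are then within $\eta$ of each other in $S_u$.

Otherwise $\theta_a^i>t$, and we call it *long*. The subsegment of radius $t$ about its illegal turn is then a $(0,t)$-cusp. Each of the two remaining end segments has length at most $\eta$, since $\theta_a^i-t\le\omega-t\le v(t)$.

Color $i\in\{0,\dots,M\}$ by recording, for each $a$ modulo $k$, either "short" or the orbit of the ordered pair of endpoints of the cusp in $S_u$. By Lemma 3.1, there are at most $(N_1+1)^k$ colors. Choose a monochromatic progression
$$i_m=i_0+m\nu,\qquad 0\le m\le2n+1,$$
and put $\Psi=\Phi^\nu$ and $\gamma_m=\Phi^{i_m}(\gamma)$.

Call an element *tiny* if its translation length in $S_u$ is at most $(2k+2)\eta$. By (6.2), tiny loops miss the longest edge of $S_u/F$. So Lemma 6.1 gives
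$$w,\Psi w,\dots,\Psi^{2n}w\text{ all tiny}\quad\Longrightarrow\quad w=1. \tag{6.3}$$
If all indices $a$ were short along the progression, all the $\gamma_m$ would be tiny. Thus some index is long.

**Step 3: align the cusps.** For a long index $a$ and $0\le m\le2n$, let $g_{a,m}\in F$ be the unique element carrying the endpoints in $S_u$ of the cusp of $\rho_a^{i_m}$ to those of the cusp of $\rho_a^{i_{m+1}}$. By uniqueness,
$$g_{a+k,m}=\gamma_{m+1}\,g_{a,m}\,\gamma_m^{-1}. \tag{6.4}$$
We claim that
$$g_{a,m+1}=\Psi(g_{a,m})\qquad(m<2n). \tag{6.5}$$

Let $\alpha_m:[0,c]\to T_0$ parametrize the initial segment of $\rho_a^{i_m}$ by arclength. This segment is legal. By Lemma 2.2 at time $u$, the element $g_{a,m}$ carries the midpoint of the first cusp to the midpoint of the second in $T_0$. After this translation, their first halves therefore have the same $h$-image. Each $\rho_a^{i_m}$ enters its cusp within distance $\eta$ of its start, so
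$$|h(g_{a,m}\alpha_m(x))-h(\alpha_{m+1}(x))|\le2\eta\qquad(0\le x\le c). \tag{6.6}$$

The map $\tilde f^\nu$ multiplies the pseudometric $|hp-hq|$ on $T_0$ by at most $\lambda^\nu$. Moreover, $\tilde f^\nu\alpha_m(x)=\alpha_{m+1}(\lambda^\nu x)$ whenever $\lambda^\nu x\le c$. Applying $\tilde f^\nu$ to (6.6) gives
$$|h(\Psi(g_{a,m})\alpha_{m+1}(x))-h(\alpha_{m+2}(x))|\le2\lambda^\nu\eta\qquad(0\le x\le c).$$
Compare this with (6.6) for $m+1$. The element $g_{a,m+1}^{-1}\Psi(g_{a,m})$ moves every point of $h\alpha_{m+1}$ by at most $4\lambda^M\eta<v_2$. The image of $\alpha_{m+1}$ in $T_1$ is legal and has length $c\ge3v_1$. Lemma 6.2 now proves (6.5).

**Step 4: conclude.** Let $a<a'$ be consecutive long indices, so that $a'\le a+k$. In $S_u$, let $x_m$ be the terminal endpoint of the cusp of $\rho_a^{i_m}$, and let $x'_m$ be the initial endpoint of the cusp of $\rho_{a'}^{i_m}$. The intervening indices are short, so $|x_m-x'_m|\le(k+1)\eta$.

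Put $w_m=g_{a,m}^{-1}g_{a',m}$. Then $|w_mx'_m-x_m|=|x'_{m+1}-x_{m+1}|$, so $w_m$ is tiny. By (6.5), $w_m=\Psi^m(w_0)$. By (6.3), $w_0=1$.

Thus $g_{a,0}$ is the same element $g$ for all long $a$. Equation (6.4) gives $\Psi(\gamma_0)=\gamma_1=g\gamma_0g^{-1}$. So $\phi^\nu$ fixes a simple class, and hence fixes the conjugacy class of the smallest free factor containing it. This contradicts full irreducibility. ∎

In particular, every simple class has finite level.

**Proposition 6.5.** *There is a uniform $J_3$ such that $\operatorname{lev}(z')\le\operatorname{lev}(z)+J_3$ whenever the nontrivial classes $z,z'$ lie in a common proper free factor.*

*Proof.* Call a factor $B$ *$(k,j)$-tame* if it has a basis $\{b_i\}$ such that all the loops $b_i$ and $b_ib_l$ have at most $k$ illegal turns in $T_j/F$. This property persists as $j$ increases. We use two observations.

1. These loops cover the core graph of $B$ over $T_j/F$. Otherwise, by Serre's lemma, $B$ would be elliptic in the nontrivial splitting defined by a missed edge. So the core can be subdivided into legal arcs whose number is bounded in terms of $k$ and $n$.
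2. Conversely, a factor represented by a connected graph with $m$ edges, each mapping to a legal path in $T_j/F$, is $(4m,j)$-tame. To see this, use the basis given by a maximal tree.

Put $j_0=\operatorname{lev}(z)+J_1$, and suppose that $\operatorname{lev}(z')>j_0$. Apply Lemma 6.3 to $z$ and the common factor. The longest edge of $U/F$ has legal image longer than $6nv_{j_0}$. The axes of $z'$ map isometrically, so $z'$ misses this edge. By observation 2, $z'$ lies in a proper $(k_0,j_0)$-tame factor $B_0$, with $k_0$ uniform.

Suppose inductively that $z'$ lies in a proper $(k_i,j_i)$-tame factor $B_i$. By Lemma 6.4, a basis element of $B_i$ has level at most $j_i+J_2(k_i)$. Put
$$j_{i+1}=j_i+J_2(k_i)+J_1,$$
and apply Lemma 6.3 to this element and $B_i$. The longest edge of $U/F$ gives an embedded open legal arc, longer than $6nv_{j_{i+1}}$, in the core of $B_i$ over $T_{j_{i+1}}/F$. This core has fewer than $2n$ branch points. So it has a legal arc of length $3v_{j_{i+1}}$ containing no branch point.

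If $\operatorname{lev}(z')>j_{i+1}$, then $z'$ misses that arc. The subgraph crossed by $z'$ then represents a factor $B_{i+1}$ of smaller rank. By the two observations, it is $(k_{i+1},j_{i+1})$-tame, with $k_{i+1}$ depending only on $k_i$ and $n$.

The rank cannot drop $n$ times. Hence $\operatorname{lev}(z')\le j_i$ for some $i\le n$, and $j_i-\operatorname{lev}(z)$ is uniformly bounded. ∎

*Proof of Theorem C.* Let $z$ be primitive. Apply Proposition 6.5 along a geodesic from $z$ to $\phi^mz$. By (6.1),
$$m=\operatorname{lev}(z)-\operatorname{lev}(\phi^mz)\le J_3\bigl(d(z,\phi^mz)+1\bigr).$$
So $\phi$ has translation length at least $1/J_3$. Since we replaced the original element only by a uniformly bounded power, the theorem follows. ∎

## 7. Proof of Theorem A

Fix $r\ge1$. After increasing $r$ by a constant, we may assume that $x$ and $y$ are primitive classes. Assume that $R=d(x,y)$ is at least a sufficiently large uniform multiple of $r$.

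Let $\mathcal S$ be the set of elements moving both $x$ and $y$ by at most $r$. Let $o$ be a middle vertex of $[x,y]$. By hyperbolicity, each element of $\mathcal S$ moves $o$ by $O(r)$. Fix a torsion-free subgroup $\Gamma\le\mathrm{Out}(F)$ of finite index, such as the kernel of the action on $H_1(F;\mathbb Z/3)$. Fix a uniform $D$ that is large compared with $K$ and $\delta$, and write $\mathfrak g=\mathfrak g_D$.

### Step 1: reduce to elements that preserve germs

Apply Theorem 4.2(a) at the vertex a quarter of the way from $x$ to $y$. Apply it again with $x$ and $y$ exchanged. We obtain a partition of $\mathcal S$ into at most $N^2[\mathrm{Out}(F):\Gamma]$ parts with the following property. If $g,g'$ are in the same part, then $g^{-1}g'\in\Gamma$, and
$$\mathfrak g(gx,H)=\mathfrak g(g'x,H)\ne\emptyset,\qquad \mathfrak g(gy,H)=\mathfrak g(g'y,H)\ne\emptyset$$
for every Cayley tree $H$ within $R/5$ of $o$.

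Fix a part $\mathcal S_0$ and an element $g_0\in\mathcal S_0$, and put $\mathcal A=g_0^{-1}\mathcal S_0\subset\Gamma$. It suffices to show that $|\mathcal A|=O(r)$. Every $a\in\mathcal A^{\pm1}$ moves $x$ by at most $2r$ and satisfies
$$\mathfrak g(ax,H)=\mathfrak g(x,H)\ne\emptyset,\qquad \mathfrak g(ay,H)=\mathfrak g(y,H)\ne\emptyset\qquad\text{if }d(o,H)\le R/6. \tag{7.1}$$

### Step 2: a finite set that is locally invariant

Choose a Cayley tree $H_0$ uniformly close to $o$, and define
$$\mathcal R=\{g\in\Gamma:\ \mathfrak g(g^{-1}x,H_0)=\mathfrak g(x,H_0),\ \ \mathfrak g(g^{-1}y,H_0)=\mathfrak g(y,H_0)\}.$$
This set contains $1$. By (4.1), every $g\in\mathcal R$ satisfies
$$(g^{-1}x|x)_o\ge D-O(1),\qquad (g^{-1}y|y)_o\ge D-O(1). \tag{7.2}$$
Since $(x|y)_o=0$, hyperbolicity gives $(g^{-1}x|g^{-1}y)_o=O(1)$. Thus $go$ is uniformly close to $[x,y]$.

Define the *height* of $g\in\Gamma$ by $b(g)=d(x,go)-d(x,o)$. It follows that there is a uniform $C_0$ with
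$$|b(g)-b(g')|\le d(go,g'o)\le|b(g)-b(g')|+C_0\qquad(g,g'\in\mathcal R). \tag{7.3}$$

*The set $\mathcal R$ is finite.* Choose a basis $x=x_1,\dots,x_n$, and a Cayley tree $Y$ whose basis contains $y$. Let $z$ be one of the primitive classes $x_i$ or $x_ix_j$, with $i\ne j$. These are all uniformly close to $x$. By (7.2) and the choice of $D$, Theorem 4.2(b) at $o$ applies to $g^{-1}z$ and $g^{-1}Y$ for every $g\in\mathcal R$. It gives
$$|g^{-1}z|_T\le M|g^{-1}z|_{g^{-1}Y}=M|z|_Y,$$
with $T$ and $M$ independent of $g$.

Represent $g^{-1}$ by an automorphism $\Theta$. The last inequality bounds the translation lengths of the $\Theta(x_i)$ in $T$, and the distances between their axes, independently of $g$. By Helly's property for subtrees, some point of $T$ is moved by each $\Theta(x_i)$ a distance bounded independently of $g$. After composing $\Theta$ with an inner automorphism, this point lies in a fixed compact set. There are then only finitely many possibilities for $\Theta$.

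*Local invariance.* Suppose that $g\in\mathcal R$, $d(o,gH_0)\le R/6$ and $a\in\mathcal A^{\pm1}$. Apply (7.1) to $a^{-1}$ at $gH_0$, and translate by $g^{-1}$. This shows that $ag\in\mathcal R$. Also $|b(ag)-b(g)|\le2r$ for every $g\in\Gamma$.

Put $E=R/10$ and $\mathcal R_E=\{g\in\mathcal R:|b(g)|\le E\}$. For every product $w$ of at most four elements of $\mathcal A^{\pm1}$, we conclude that
$$w^{\pm1}\mathcal R_E\subset\mathcal R,\qquad |b(wg)-b(g)|\le8r\quad(g\in\Gamma). \tag{7.4}$$

### Step 3: flux

Let $\chi(g)=1$ if $b(g)>0$, and $\chi(g)=0$ otherwise. For $w$ as in (7.4), define
$$\operatorname{fl}(w)=\sum_{g\in\mathcal R}\bigl(\chi(wg)-\chi(g)\bigr).$$
Only elements with $|b(g)|\le8r$ contribute. By (7.4), the sets $w\mathcal R$ and $\mathcal R$ have the same elements in that range of heights. Hence
$$\operatorname{fl}(aw)=\operatorname{fl}(a)+\operatorname{fl}(w)$$
whenever $a\in\mathcal A^{\pm1}$ and $w$ is a product of at most three such elements. In particular, the commutator of two elements of $\mathcal A$ has zero flux.

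**Lemma 7.1.** *If $w\ne1$ is a product of at most four elements of $\mathcal A^{\pm1}$, then $\operatorname{fl}(w)\ne0$ and $w$ is fully irreducible.*

*Proof.* The element $w$ has infinite order. So the finite set $\mathcal R_E$ is partitioned into maximal *strings* $g,wg,\dots,w^mg$. By (7.4), both ends of every string have $|b|>E-8r$. The flux sum telescopes along strings. A string contributes $+1$ if it runs from negative to positive height, $-1$ if it runs from positive to negative height, and $0$ otherwise.

We claim that the height interval $[0,E/2]$ cannot be crossed both upwards and downwards, whether by the same string or by different ones. Suppose otherwise. Take a minimal upward crossing $g,\dots,w^mg$ and a minimal downward crossing $g',\dots,w^{m'}g'$. For $0\le i\le\min(m,m')$, put
$$\Delta_i=b(w^ig')-b(w^ig).$$
This sequence starts at a value at least $E/2$, ends at a negative value, and changes by at most $16r$ at each step. But $d(w^igo,w^ig'o)$ is constant, so (7.3) gives $|\Delta_i|\ge E/2-C_0>16r$ throughout. This is a contradiction. The same argument applies to $[-E/2,0]$.

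Consider the string through $1$, noting that $b(1)=0$. If it ends at positive height, it crosses $[0,E/2]$ upwards. By the claim, it starts at negative height, and no string contributes $-1$. So $\operatorname{fl}(w)>0$. If it ends at negative height, then similarly $\operatorname{fl}(w)<0$.

For the second assertion, let $i\ge1$ be least with $|b(w^i)|\ge E/4$, and put $L=d(o,w^io)\ge E/4$. For $0\le j\le i$, (7.3) gives $d(o,w^jo)\le E/4+8r+C_0$. The triangle inequality then gives $|b(w^j)|<E$ for $0\le j\le2i$. By (7.4) and induction, all these powers lie in $\mathcal R_E$.

For $0\le j\le i$, the difference $b(w^{i+j})-b(w^j)$ has absolute value at least $L-C_0$, and it changes by at most $16r$ at each step. So its sign is constant. Adding its values at $j=0$ and $j=i$ gives
$$d(o,w^{2i}o)\ge2L-2C_0>d(o,w^io)+2\delta .$$
By the standard criterion for isometries of a hyperbolic space, $w^i$ is loxodromic. Thus $w$ has no periodic vertex in $\mathcal F$, which means that it is fully irreducible. ∎

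### Step 4: conclusion

Commutators of elements of $\mathcal A$ have zero flux, so by Lemma 7.1 they are trivial. If $\mathcal A\ne\{1\}$, then $\mathcal A$ therefore lies in the centralizer in $\Gamma$ of a fully irreducible element. This centralizer is virtually cyclic [BFH1, Theorem 2.14] and torsion-free. So it is generated by a single fully irreducible element $\psi$.

If $\psi^m\in\mathcal A$, then Theorem C gives
$$|m|\,\tau_0\le d(x,\psi^mx)\le2r.$$
Hence $|\mathcal A|\le4r/\tau_0+1$, and
$$|\mathcal S|\le N^2\,[\mathrm{Out}(F):\Gamma]\,(4r/\tau_0+1).$$
This proves Theorem A. ∎
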